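\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

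\title[Additive polylogarithms and infinitesimal $K$-theory]{Additive polylogarithms and the infinitesimal analogue of Zagier's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G55, 19D55, 19E15}

\begin{abstract}
We construct additive polylogarithms of every weight $n$ and every modulus $m$ over a field $k$ of characteristic zero, and prove the analogue of Zagier's conjecture for the relative $K$-theory of $k[t]/(t^m)$. We also prove it for all Artinian complete intersections over fields algebraic over $\Q$. Our tool is an explicit morphism from the polylogarithmic complex to a truncated de Rham complex.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}

\section{Introduction}

Zagier \cite{Zag91} conjectured that the group $K_{2n-1}(F)\otimes\Q$ of a number field $F$ can be described by linear combinations of elements of $F$ satisfying an inductive condition, on which the regulator is a single-valued version of the classical polylogarithm $\Li_n$. Goncharov \cite{Gon95} extended the conjecture to all fields and all $K$-groups by means of his polylogarithmic complexes (see \cite{GR18} and \cite{KRS26} for later developments). The infinitesimal counterpart of this theory, in which $F$ is replaced by $k_m:=k[t]/(t^m)$ for a field $k$ of characteristic zero, goes back to Cathelineau \cite{Cat96}, Bloch--Esnault \cite{BE03} and Goncharov \cite{Gon04}. Here the regulator takes values in $k$, and the functions which should express it are called additive polylogarithms. In weight $n=2$, \"Unver constructed these functions for every $m$ and proved that they compute relative $K$-theory \cite{Unv09}. He later defined a regulator of weight two for more general nilpotent thickenings \cite{Unv20}. For $m=2$, he constructed additive polylogarithms of every weight and proved functional equations for them \cite{Unv10}. We refer to \cite{Unv21} for a survey. As far as we know, no construction was available when $m,n\geq3$, and the analogue of Zagier's conjecture was not known in general weight. In this article we treat all $m$ and $n$.

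Let $R=k\oplus\m$ be an Artinian local $k$-algebra, and let $R^\flat$ be the set of $x\in R$ such that $x(1-x)$ is a unit. We define an additive polylogarithm $\li_n$ on $R^\flat$ (see Definition \ref{def: li}). Using it in place of the single-valued polylogarithm in Zagier's inductive procedure, we obtain quotients $B_n(R)$ of $\Q[R^\flat]$ and a complex
\[
\Gamma(R,n)\colon\quad B_n(R)\to B_{n-1}(R)\otimes V\to\cdots\to B_2(R)\otimes\Lambda^{n-2}V\to\Lambda^nV
\]
in degrees $1,\ldots,n$, where $V=R^\times\otimes\Q$. Its infinitesimal part $\Gamma^\circ(R,n)$ is the kernel of the reduction to $\Gamma(k,n)$. Suppose that $R$ is a complete intersection, and that either $k$ is algebraic over $\Q$ or $R$ comes from a graded $\Q$-algebra. Our main result, Theorem \ref{main theorem}, gives maps
\[
H^i(\Gamma^\circ(R,n))\longrightarrow K_{2n-i}^{(n)}(R,\m)
\]
which are surjective for all $i$ and bijective for $i=1$. Thus every relative class is represented by a cocycle made of classical polylogarithmic symbols. As with Zagier's definition, injectivity for $i=1$ is built into $B_n(R)$, and the point is surjectivity.

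We also consider a complex $\ol\Gamma(R,n)$ in which the constants $k^\times$ are disregarded. Its relations are defined without reference to any regulator: they are the combinations which can be lifted, to every finite order, to functional equations of $\Li_n$. For complete intersections over fields algebraic over $\Q$, we prove in Theorem \ref{thm: reduced} that this complex computes relative $K$-theory in all weights and all degrees. This is an infinitesimal form of Goncharov's conjecture.

For truncated polynomial rings, our result takes the following explicit form. Write $x\in k_m^\flat$ as $x=ae^u$ and $1-x=(1-a)e^{-v}$, where $a\in k$ and $u,v\in tk[t]$ have degree $<m$. Let $\li_{n,w}(x)\in k$ be the coefficient of $t^w$ in the power series
\begin{equation}\label{eq: explicit}
\sum_{p\geq n}\Li_{n-p}(a)\frac{u^p}{p!}-\frac{u^{n-1}v}{n!}.
\end{equation}

\begin{corollary}[=Corollary \ref{cor: main}]
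Let $m,n\geq2$. The functions $\li_{n,w}$ for $(n-1)m<w<nm$ satisfy all functional equations of $\Li_n$, and they induce an isomorphism
\[
H^1(\Gamma^\circ(k_m,n))\xrightarrow{\ \cong\ }k^{m-1}\cong K^{(n)}_{2n-1}(k_m,(t)).
\]
\end{corollary}

Only polylogarithms of non-positive index occur in \eqref{eq: explicit}. These are the rational functions
\[
\Li_{-e}(z)=\Bigl(z\frac{d}{dz}\Bigr)^e\frac{z}{1-z}\qquad(e\geq0),
\]
and $\Li_{-e}(z)$ is a polynomial of degree $e+1$ in $1/(1-z)$ with rational coefficients.

Two questions are left open. We do not prove that the relations in $B_n(R)$ are generated by exact functional equations, and we do not prove injectivity for $\Gamma^\circ(R,n)$ in degrees $i>1$.

\tableofcontents

The article is arranged in the following way. In \S\ref{section: K}, we recall how relative $K$-theory is computed by a truncated de Rham complex. In \S\ref{section: li}, we define the additive polylogarithm and study its functional equations. In \S\ref{section: complex}, we construct the regulator on $\Gamma(R,n)$ and compute the cohomology of $\ol\Gamma(R,n)$. In \S\ref{section: main}, we restore the constants and prove the main theorem.

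\section{Infinitesimal $K$-Theory}\label{section: K}

Throughout, $k$ is a field of characteristic zero. Tensor, symmetric and exterior products are taken over $\Q$, and $\Omega^\bullet_A$ means $\Omega^\bullet_{A/\Q}$. By an \emph{Artinian $k$-algebra} we mean a finite dimensional commutative local $k$-algebra $R=k\oplus\m$. We fix $N\geq1$ with $\m^N=0$. A \emph{morphism} from $R$ to an Artinian $k'$-algebra is a ring homomorphism which maps $k$ into $k'$. This section collects known facts on the relative $K$-groups of $R$.

\subsection{The Truncated de Rham Complex}

We begin with the notion of a presentation.

\begin{definition}
A \emph{presentation} of $R$ is a surjection of $k$-algebras $P=k\otimes\Sym W\to R$, where $W$ is a $\Q$-vector space, possibly of infinite dimension, which is mapped into $\m$. We denote its kernel by $I$.
\end{definition}

Let $P^{\geq j}$ be the ideal of polynomials with no terms of degree $<j$. Then
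\begin{equation}\label{eq: inclusions}
P^{\geq jN}\subset I^j\subset P^{\geq j},\qquad P^{\geq1}/I=\m.
\end{equation}
We define the \emph{total degree} on $\Omega_P^\bullet=\Omega^\bullet_k\otimes\Sym W\otimes\Lambda^\bullet W$ by giving degree $0$ to $\Omega^\bullet_k$ and degree $1$ to $w$ and $dw$ for $w\in W$. Let $\Omega_P^{\bullet,+}$ be the subcomplex of positive total degree. Let $\iota$ be the contraction with the Euler vector field, so that $\iota(dw)=w$ and $\iota(\Omega^\bullet_k)=0$. We let $h=\iota/p$ in total degree $p>0$, and $h=0$ in total degree $0$. By Cartan's formula,
\begin{equation}\label{eq: homotopy}
dh+hd=\id\quad\text{on }\Omega_P^{\bullet,+}.
\end{equation}
Moreover $h(\eta\wedge\gamma)=h(\eta)\wedge\gamma$ for $\gamma\in\Omega_k^\bullet$.

\begin{definition}
For $n\geq1$, we let $C(P,n)$ be the quotient complex of $\Omega_P^{\bullet,+}$ given by
\[
C^q(P,n):=\Omega_P^{q,+}/I^{n-q}\Omega_P^q\quad(0\leq q<n),\qquad C^q(P,n):=0\quad(q\geq n).
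\]
We define $\ol C(P,n)$ in the same way using $\Omega^\bullet_{P/k}$. We denote the cohomology groups of these complexes by $H^q_\dR(R,n)$ and $\ol H{}^q_\dR(R,n)$.
\end{definition}

The two complexes coincide if $k$ is algebraic over $\Q$. The notation is justified by the following standard lemma.

\begin{lemma}\label{lem: independence}
The groups $H^q_\dR(R,n)$ and $\ol H{}^q_\dR(R,n)$ do not depend on the presentation, and they are functorial in $R$.
\end{lemma}

\begin{proof}
Let $f\colon R\to R'$ be a morphism, and let $P$ and $P'$ be presentations with kernels $I$ and $I'$. Then $f$ lifts to a homomorphism $P\to P'$ which agrees with $f$ on $k$ and maps $W$ into $P'^{\geq1}$. It is enough to show that any two such lifts $\phi_0,\phi_1$ induce homotopic maps. Define $\Phi\colon P\to P'[\tau]$ by $\Phi|_k=f|_k$ and $\Phi(w)=(1-\tau)\phi_0(w)+\tau\phi_1(w)$. Both $\Phi(I)$ and $\partial_\tau\Phi(P)$ lie in $I'[\tau]$. Hence the usual homotopy, obtained by applying $\Phi$, contracting with $\partial_\tau$ and integrating over $[0,1]$, maps $I^j\Omega_P^q$ into $I'^{j+1}\Omega_{P'}^{q-1}$ for all $j\geq0$. It therefore descends to $C$. The same argument applies to $\ol C$.
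\end{proof}

\begin{example}\label{ex: truncated}
Let $R=k_m$ and $P=k[t]$. The summand $\Omega_k^q\,t^w$ survives in $C^q(P,n)$ when $0<w<(n-q)m$, and $\Omega_k^q\wedge t^{w-1}dt$ survives in $C^{q+1}(P,n)$ when $0<w\leq(n-q-1)m$. The summands $\Omega^q_k\,t^w$ with $w>(n-q-1)m$ form a subcomplex with zero differential. The quotient by this subcomplex is acyclic, as one sees by filtering by the degree in $\Omega_k^\bullet$. Hence
\[
H^q_\dR(k_m,n)=\bigoplus_{(n-q-1)m<w<(n-q)m}\Omega_k^q\,t^w\qquad(0\leq q<n).
\]
\end{example}

\subsection{Comparison with $K$-Theory}

We denote by $K_i^{(n)}(R,\m)$ the part of Adams weight $n$ of the relative $K$-group $K_i(R,\m)\otimes\Q$. Goodwillie's isomorphism \cite{Goo86} between relative $K$-theory and relative cyclic homology over $\Q$ restricts to
\[
K_i^{(n)}(R,\m)\cong HC^{(n-1)}_{i-1}(R,\m)
\]
by \cite{Cat91} and \cite{CHW09}. For a local complete intersection $P/I$, with $P$ smooth over a field of characteristic zero, Feigin and Tsygan \cite{FT85} identified $HC^{(n-1)}_{2n-2-q}(P/I)$ with the $q$-th cohomology of
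\[
P/I^n\to\Omega^1_P/I^{n-1}\Omega_P^1\to\cdots\to\Omega_P^{n-1}/I\Omega_P^{n-1},
\]
where cyclic homology and differentials are taken over that field. This passes to filtered colimits, and $k$ is a filtered colimit of smooth $\Q$-algebras. Removing the direct summand coming from $k$, we obtain the following.

\begin{theorem}[\cite{Goo86}, \cite{Cat91}, \cite{CHW09}, \cite{FT85}]\label{thm: K}
If $R$ is a complete intersection, then there are natural isomorphisms
\[
K^{(n)}_{2n-i}(R,\m)\cong H^{i-1}_\dR(R,n).
\]
\end{theorem}

This is the only result on $K$-theory which we use.

\section{The Additive Polylogarithm}\label{section: li}

From now on, unless stated otherwise, $P$ is the presentation with $W=\m$. It is functorial in $R$. We write $\br u\in P$ for the variable corresponding to $u\in\m$. Thus $\br u$ is $\Q$-linear in $u$, and $\br{u}\br{u'}-\br{uu'}$ is an element of $I$. By \eqref{eq: inclusions}, any formal power series in these variables has a well-defined class in $P/I^j$.

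\subsection{Definition and Differential Equation}

We write the group $V:=R^\times\otimes\Q$ additively. The logarithm gives a decomposition $V=V_0\oplus\m$, where $V_0:=k^\times\otimes\Q$. For $x\in R^\flat$, we always define $a\in k^\flat=k\setminus\{0,1\}$ and $u,v\in\m$ by
\[
x=ae^u,\qquad 1-x=(1-a)e^{-v}.
\]
Taylor's formula gives $v=\sum_{p\geq1}\Li_{1-p}(a)u^p/p!$. Functions on $R^\flat$ are extended linearly to $\Q[R^\flat]$.

\begin{definition}\label{def: li}
For $j\geq1$ and $x\in R^\flat$, we let
\[
E_j(x):=\sum_{p\geq j}\Li_{j-p}(a)\frac{\br u^p}{p!},\qquad
\li_j(x):=E_j(x)-\frac{\br u^{j-1}\br v}{j!}.
\]
Unless stated otherwise, we regard these series as elements of $P^{\geq j}/I^j$. We call $\li_j$ the \emph{additive polylogarithm} of weight $j$.
\end{definition}

In $P^{\geq1}/I=\m$, we have $E_1(x)=v$ and $\li_1(x)=0$.

\begin{remark}
The series $E_j(x)$ is the Taylor expansion of $\Li_j(ae^{\br u})$ with its transcendental terms removed. Let $\tilde u\in P$ be any lift of $u$, let $\tilde E_j$ be the same series in $\tilde u$, and let $\varepsilon:=\tilde u-\br u\in I$. Then
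\[
E_j(x)\equiv\sum_{i=0}^{j-1}\frac{(-\varepsilon)^i}{i!}\tilde E_{j-i}\pmod{I^j}.
\]
This has the shape of the sum $\sum_i(-\log|x|)^i\Li_{j-i}(x)/i!$ from which the Bloch--Wigner--Ramakrishnan functions are formed (\cite{Ram86}, \cite{Zag90}), with $\varepsilon$ in the role of $\log|x|$. The idea of obtaining additive polylogarithms by lifting to a smooth algebra is due to \"Unver \cite{Unv09}, \cite{Unv10}, \cite{Unv20}.
\end{remark}

For $j\geq2$, we define the \emph{symbol} and the \emph{reduced symbol} of $x\in R^\flat$ by
\begin{align*}
\sigma_j(x)&:=\bigl((1-x)\wedge x\bigr)\otimes x^{\otimes(j-2)}\in\Lambda^2V\otimes V^{\otimes(j-2)},\\
\ol\sigma_j(x)&:=(u\wedge v)\otimes u^{\otimes(j-2)}\in\Lambda^2\m\otimes\m^{\otimes(j-2)}.
\end{align*}
The second is the image of the first under the projection $V\to\m$. For $y=be^w\in R^\times$ with $b\in k^\times$ and $w\in\m$, we let $\omega_y:=d\log b+d\br w$. This is a closed form depending linearly on $y\in V$. We put $\omega_{y_1\wedge\cdots\wedge y_q}:=\omega_{y_1}\wedge\cdots\wedge\omega_{y_q}$. Finally, with $\alpha:=d\log a$ and $\beta:=-d\log(1-a)$, we let
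\[
\theta_j(x):=\br u^{j-2}\left(\frac{\br v\alpha-\br u\beta}{(j-1)!}+\frac{\br v\,d\br u-\br u\,d\br v}{j!}\right)\in\Omega_P^{1,+}.
\]
The expression in parentheses is bilinear and alternating in the pair $(x,1-x)\in V\times V$. Hence $\theta_j(x)$ is a linear function of $\sigma_j(x)$, and its image in $\Omega^1_{P/k}$ is a linear function of $\ol\sigma_j(x)$.

\begin{lemma}\label{lem: differential}
For $j\geq2$, we have the identity of formal series
\begin{equation}\label{eq: dli}
d\li_j(x)=\li_{j-1}(x)\,\omega_x+\theta_j(x).
\end{equation}
Moreover, $d\theta_2(x)=-\omega_{1-x}\wedge\omega_x$, and $d\theta_j(x)=-\theta_{j-1}(x)\wedge\omega_x$ for $j\geq3$.
\end{lemma}

\begin{proof}
We have $d\Li_{-e}(a)=\Li_{-e-1}(a)\alpha$ and $\Li_0(a)\alpha=\beta$. Differentiating term by term gives
\[
dE_j(x)=E_{j-1}(x)\bigl(\alpha+d\br u\bigr)-\frac{\br u^{j-1}}{(j-1)!}\beta.
\]
Substituting $E_{j-1}(x)=\li_{j-1}(x)+\br u^{j-2}\br v/(j-1)!$ and subtracting $d(\br u^{j-1}\br v)/j!$, we obtain \eqref{eq: dli}. Since $\beta\wedge\alpha=0$,
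\[
d\theta_2(x)=(\beta+d\br v)\wedge(\alpha+d\br u)=-\omega_{1-x}\wedge\omega_x.
\]
For $j\geq3$, apply $d$ to \eqref{eq: dli} and use \eqref{eq: dli} for $j-1$.
\end{proof}

\subsection{Functional Equations}

Recall from \cite{Zag91} that functional equations of the classical polylogarithm correspond to combinations of functions whose symbol vanishes. In this subsection we show that $\li_n$ satisfies all of them, and we prove a converse.

For $\xi=\sum c_x[x]\in\Q[R^\flat]$ and a linear form $\varphi\colon V\to\Q$, we let $\xi_\varphi:=\sum c_x\varphi(x)[x]$. Linear forms on $\m$ or on $V_0$ are viewed as linear forms on $V$. Let $T:=k[t_1,\ldots,t_e]$, $\n:=(t_1,\ldots,t_e)$ and $T_M:=T/\n^M$.

\begin{proposition}\label{prop: functional}
Let $n\geq2$, let $\hat T:=k[[t_1,\ldots,t_e]]$, and let $f\colon\hat T\to R$ be a local $k$-homomorphism. If $\xi\in\Q[\hat T^\flat]$ satisfies $\ol\sigma_n(\xi)=0$, then $\li_n(f(\xi))=0$.
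\end{proposition}

The hypothesis holds in particular if $\sigma_n(\xi)=0$, and hence if $\xi$ is a relation in Goncharov's group $\mathcal B_n$ of the fraction field of $\hat T$. Since $f$ factors through $T_N$, the proposition is a consequence of the next lemma.

\begin{lemma}\label{lem: functional}
Let $n\geq2$, $L\geq1$ and $M\geq2^{n-1}L$. If $\xi\in\Q[T_M^\flat]$ satisfies $\ol\sigma_n(\xi)=0$, then $\li_n$ vanishes on the image of $\xi$ in $\Q[T_L^\flat]$.
\end{lemma}

\begin{proof}
We use induction on $n$. Let $\xi'=\sum c_x[x]$ be the image of $\xi$ in $\Q[T_{2L}^\flat]$, and let $P$, $I$ and $\m$ refer to $T_{2L}$. By \eqref{eq: dli} and $\ol\sigma_n(\xi')=0$, the differential of $\li_n(\xi')$ in $\ol C{}^1(P,n)=P/I^{n-1}\otimes\m$ is $\sum c_x\li_{n-1}(x)\otimes u$. If $n=2$, this vanishes because $\li_1=0$. If $n\geq3$, its contraction with a linear form $\varphi$ on $\m$ is $\li_{n-1}(\xi'_\varphi)$. Pulling $\varphi$ back to $T_M$, we have $\ol\sigma_{n-1}(\xi_\varphi)=0$, so that $\li_{n-1}(\xi'_\varphi)=0$ by the induction hypothesis. In both cases, $\li_n(\xi')$ lies in $\ol H{}^0_\dR(T_{2L},n)$.

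It remains to see that $\ol H{}^0_\dR(T_{2L},n)\to\ol H{}^0_\dR(T_L,n)$ is zero. By Lemma \ref{lem: independence}, we may use the presentation $T$ for both algebras. A cocycle on the left is then represented by a polynomial $g\in\n$ whose partial derivatives lie in $\n^{2L(n-1)}$. Such a polynomial lies in $\n^{2L(n-1)+1}\subset\n^{Ln}$.
\end{proof}

\begin{definition}\label{def: formal}
Let $j\geq2$. We say that $\xi\in\Q[R^\flat]$ is a \emph{formal functional equation} of weight $j$ if, for every surjection $R'\to R$ of Artinian $k$-algebras, it lifts to some $\xi'\in\Q[R'^\flat]$ with $\ol\sigma_j(\xi')=0$. We denote the space of such $\xi$ by $\ol\cR_j(R)$, and we let $\ol B_j(R):=\Q[R^\flat]/\ol\cR_j(R)$.
\end{definition}

To describe this space, we use the relative differential $P\to\Omega^1_{P/k}=P\otimes\m$. It maps $I^j$ into $I^{j-1}\otimes\m$, and for $j\geq2$ it maps $E_j(x)$ to $E_{j-1}(x)\otimes u$. In particular, if $\partial_\varphi$ is the $k$-derivation of $P$ with $\partial_\varphi\br u=\varphi(u)$, then
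\begin{equation}\label{eq: contraction}
\partial_\varphi E_j(\xi)=E_{j-1}(\xi_\varphi)
\end{equation}
for any linear form $\varphi$ on $\m$. Differentiating $j-1$ times and reducing modulo $I$, we obtain a map
\[
D_j\colon P^{\geq j}/I^j\to\m^{\otimes j},\qquad D_jE_j(x)=v\otimes u^{\otimes(j-1)}.
\]
We have $D_j\br u^j=j!\,u^{\otimes j}$. Hence $D_j$ maps $\Sym^j\m$ isomorphically onto the symmetric tensors, and we may regard $\Sym^j\m$ as a subspace of $P^{\geq j}/I^j$.

\begin{proposition}\label{prop: formal}
For $j\geq2$ and $\xi\in\Q[R^\flat]$, the following are equivalent.
\begin{enumerate}
\item $\xi$ is a formal functional equation of weight $j$.
\item $\ol\sigma_j(\xi)=0$ and $\li_j(\xi)=0$.
\item $E_j(\xi)\in\Sym^j\m$.
\end{enumerate}
Moreover, $E_j$ induces an isomorphism $\ol B_j(R)\cong P^{\geq j}/(I^j+\Sym^j\m)$.
\end{proposition}

The proof rests on the fact that a single term of $E_j$ can be isolated by finite differences.

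\begin{lemma}\label{lem: isolate}
Let $j\leq p<D$ and $\lambda\in k$. There exist finitely many $c_i\in\Q$, $a_i\in k^\flat$ and $\nu_i\in\mathbb Z$ such that, for every $R$ and every $u\in\m$, the series $\sum_ic_iE_j(a_ie^{\nu_iu})$ equals $\lambda\br u^p$ modulo terms of degree $\geq D$.
\end{lemma}

\begin{proof}
By Vandermonde's determinant, there exist $b_0,\ldots,b_{D-1}\in\Q$ with
\begin{equation}\label{eq: vandermonde}
\sum_\nu b_\nu\nu^p=p!,\qquad\sum_\nu b_\nu\nu^l=0\quad(0\leq l<D,\ l\neq p).
\end{equation}
Then $\sum_\nu b_\nu E_j(ae^{\nu u})\equiv\Li_{-e}(a)\br u^p$, where $e=p-j$. It remains to show that the values $\Li_{-e}(a)$ span $k$ over $\Q$. We have $\Li_{-e}(a)=g(z)$, where $g\in\Q[z]$ has degree $e+1$ and $z=1/(1-a)$ runs through $k\setminus\{0,1\}$. The $e$-th finite difference of $g$ has degree one. Evaluating it at $\lambda+M$ and at $M$ for a large integer $M$ and subtracting, we obtain a nonzero rational multiple of $\lambda$.
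\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: formal}]
To prove that (1) implies (2), choose a surjection $T_M\to R$ with $M=2^{j-1}N$. It factors through $T_N$, so Lemma \ref{lem: functional} applies to a lift of $\xi$.

The tensor $D_jE_j(\xi)$ is symmetric in its last $j-1$ factors. Hence it is symmetric if and only if $\ol\sigma_j(\xi)=0$. If $\mu\colon\m^{\otimes j}\to\Sym^j\m$ is the multiplication, then $\li_j=E_j-\mu D_jE_j/j!$, and $\mu D_j/j!$ is the identity on $\Sym^j\m$. This shows that (2) and (3) are equivalent.

Assume (3), and let $R'\to R$ be a surjection with kernel $J$. We use primes for the objects attached to $R'$. The map $P'\to P$ is surjective, and its kernel is the homogeneous ideal generated by the $\br w$ for $w\in J$. The map $I'\to I$ is also surjective: a lift $g$ of an element of $I$ has some image $w\in J$ in $R'$, and $g-\br w\in I'$ is another lift. Choose any lift $\xi'$ of $\xi$. By (3), we can write
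\[
E_j(\xi')\equiv g_1+g_2\pmod{I'^j},\qquad g_1\in\Sym^j\m',\quad g_2\in\Ker(P'^{\geq j}\to P).
\]
The last kernel is spanned by the elements $\lambda(\br{u+w}^p-\br u^p)$ with $\lambda\in k$, $u\in\m'$, $w\in J$ and $p\geq j$. Indeed, by scaling $w$, their span contains all $\lambda\br w\br u^{p-1}$. By Lemma \ref{lem: isolate} with $D$ large, such an element is congruent modulo $I'^j$ to the value of $E_j$ on
\[
\sum_ic_i\bigl([a_ie^{\nu_i(u+w)}]-[a_ie^{\nu_iu}]\bigr),
\]
which maps to zero in $\Q[R^\flat]$. Hence we may modify the lift $\xi'$ so that $E_j(\xi')\in\Sym^j\m'$. Then $\ol\sigma_j(\xi')=0$, which proves (1).

Finally, the elements $\lambda\br u^p$ with $p\geq j$ span $P^{\geq j}$. Hence $E_j$ maps onto $P^{\geq j}/I^j$ by Lemma \ref{lem: isolate}.
\end{proof}

\section{Polylogarithmic Complexes}\label{section: complex}

In this section we extend $\li_n$ to a morphism of complexes. It is an infinitesimal counterpart of Goncharov's regulator to real Deligne cohomology \cite{Gon02}.

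\subsection{The Regulator}

For $j\geq2$, let $\cR_j(k)\subset\Q[k^\flat]$ be the kernel of the map to Goncharov's group $\mathcal B_j(k)\otimes\Q$ of \cite{Gon95}. We use only that these subspaces are functorial in $k$, that $\sigma_2$ vanishes on $\cR_2(k)$, and that $[a]\mapsto[a]\otimes a$ maps $\cR_j(k)$ into $\cR_{j-1}(k)\otimes V_0$ for $j\geq3$. Any other choice with these properties would serve equally well. We write $\xi|_k\in\Q[k^\flat]$ for the reduction of $\xi\in\Q[R^\flat]$.

\begin{definition}\label{def: Bloch}
We define $B_j(R):=\Q[R^\flat]/\cR_j(R)$ by induction on $j\geq2$, and we denote the class of $[x]$ by $\{x\}_j$. Let $\cA_j(R)$ be the kernel of the map $\delta_j$ on $\Q[R^\flat]$ given by
\[
\delta_2[x]:=(1-x)\wedge x\in\Lambda^2V,\qquad\delta_j[x]:=\{x\}_{j-1}\otimes x\in B_{j-1}(R)\otimes V\quad(j\geq3).
\]
Then we let
\[
\cR_j(R):=\{\xi\in\cA_j(R)\mid \xi|_k\in\cR_j(k)\text{ and }\li_j(\xi)=0\}.
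\]
\end{definition}

This is Zagier's definition \cite{Zag91} with $\li_j$ as the regulator. It is functorial in $R$, and for $R=k$ it gives back $\cR_j(k)$. Both $\li_j$ and $\sigma_j$ factor through $B_j(R)$, and hence so does $\theta_j$.

We let $\Gamma(R,n)$ be the complex with $B_j(R)\otimes\Lambda^{n-j}V$ in degree $n-j+1$ for $2\leq j\leq n$, and with $\Lambda^nV$ in degree $n$. Its differential is
\[
\delta(\{x\}_j\otimes y):=\{x\}_{j-1}\otimes(x\wedge y)\quad(j\geq3),\qquad\delta(\{x\}_2\otimes y):=(1-x)\wedge x\wedge y.
\]
For $n=1$, it consists of $V$ in degree $1$. We have $\Gamma(R,n)=\Gamma(k,n)\oplus\Gamma^\circ(R,n)$, where $\Gamma^\circ(R,n)$ is the kernel of the reduction.

\begin{proposition}\label{prop: regulator}
The formulas
\begin{align*}
r(\{x\}_j\otimes y)&:=\li_j(x)\,\omega_y-h\bigl(\theta_j(x)\wedge\omega_y\bigr)&&(y\in\Lambda^{n-j}V),\\
r(y)&:=-h(\omega_y)&&(y\in\Lambda^nV)
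\end{align*}
define maps $r\colon\Gamma^i(R,n)\to C^{i-1}(P,n)$ which are functorial in $R$ and satisfy $dr=r\delta$. For $n\geq2$, we have $r(\{x\}_n)=\li_n(x)$.
\end{proposition}

\begin{proof}
The first formula is well defined, since $C^{n-j}(P,n)$ consists of forms modulo $I^j$. By \eqref{eq: homotopy} and \eqref{eq: dli},
\[
dr(\{x\}_j\otimes y)=\li_{j-1}(x)\,\omega_{x\wedge y}+h\bigl(d\theta_j(x)\wedge\omega_y\bigr).
\]
If $j\geq3$, Lemma \ref{lem: differential} shows that this is $r(\{x\}_{j-1}\otimes(x\wedge y))$. If $j=2$, the first term vanishes modulo $I$, and the second is $-h(\omega_{(1-x)\wedge x\wedge y})$. The last assertion holds because $\iota\theta_n(x)=0$.
\end{proof}

\subsection{The Complex Modulo Constants}

Let $n\geq2$. We define $\ol\Gamma(R,n)$ by replacing $B_j(R)$ with $\ol B_j(R)$ and $V$ with $\m$ in the definition of $\Gamma(R,n)$. By Proposition \ref{prop: formal} and \eqref{eq: contraction}, the differential is well defined, and $\ol\Gamma(R,n)$ is a quotient of $\Gamma(R,n)$. The same proposition shows that $\li_j$ and $\ol\sigma_j$ factor through $\ol B_j(R)$. Hence $r$ induces maps
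\[
\ol r\colon\ol\Gamma{}^i(R,n)\to\ol C{}^{i-1}(P,n)
\]
which commute with the differentials.

\begin{theorem}\label{thm: reduced}
For any Artinian $k$-algebra $R$, any $n\geq2$ and any $i$, the map $\ol r$ induces an isomorphism $H^i(\ol\Gamma(R,n))\cong\ol H{}^{i-1}_\dR(R,n)$. In particular, if $k$ is algebraic over $\Q$ and $R$ is a complete intersection, then
\[
H^i(\ol\Gamma(R,n))\cong K^{(n)}_{2n-i}(R,\m).
\]
\end{theorem}

\begin{proof}
Since $I^j\subset P^{\geq j}$, we have $\ol C(P,n)=C'\oplus C''$, where $C'$ consists of all forms in $\Omega^\bullet_{P/k}$ of total degrees $1,\ldots,n-1$, and
\[
C''^{\,q}=(P^{\geq n-q}/I^{n-q})\otimes\Lambda^q\m\qquad(0\leq q<n).
\]
The complex $C'$ is acyclic by \eqref{eq: homotopy}. Define a subcomplex $S\subset C''$ by
\[
S^q:=\Sym^{n-q}\m\otimes\Lambda^q\m\quad(q\leq n-2),\qquad S^{n-1}:=\Ker(\m\otimes\Lambda^{n-1}\m\to\Lambda^n\m).
\]
It is acyclic by the exactness of the Koszul complex.

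We claim that $\ol r$ identifies $\ol\Gamma(R,n)$ with $C''/S$, up to the shift by one. For $y\in\Lambda^{n-j}\m$, the difference $\ol r(\{x\}_j\otimes y)-E_j(x)\omega_y$ has total degree $n$ and rational coefficients, so it lies in $S^{n-j}$. Hence the claim in degree $n-j+1$ is the last assertion of Proposition \ref{prop: formal}. In degree $n$, the wedge product identifies $C''^{\,n-1}/S^{n-1}$ with $\Lambda^n\m$, and it maps $\ol r(y)=-h(\omega_y)$ to $-y$. This proves the claim, and therefore the first assertion. The second follows from Theorem \ref{thm: K}.
\end{proof}

\section{The Infinitesimal Zagier Conjecture}\label{section: main}

A cocycle in $\ol\Gamma(R,n)$ satisfies Zagier's conditions only modulo $k^\times$. In this section we produce cocycles which satisfy them exactly.

\subsection{The Case of an Algebraic Residue Field}

In this subsection, we assume that $k$ is algebraic over $\Q$.

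\begin{proposition}\label{prop: section}
For $n\geq2$, some subcomplex of $\Gamma^\circ(R,n)$ maps isomorphically onto $\ol\Gamma(R,n)$. In particular, $r\colon H^i(\Gamma^\circ(R,n))\to H^{i-1}_\dR(R,n)$ is surjective for all $i$.
\end{proposition}

For the proof, we need to choose the residues $a_i$ of Lemma \ref{lem: isolate} more carefully.

\begin{lemma}\label{lem: constants}
Let $e,L\geq0$ and $\lambda\in k$. There exist finitely many $c_i\in\Q$ and $a_i\in k^\flat$ such that
\[
\sum_ic_i\Li_{-e}(a_i)=\lambda,\qquad\sum_ic_i\,a_i^{\otimes s}\otimes\Li_{-e-s}(a_i)=0\ \text{ in }V_0^{\otimes s}\otimes k\quad(1\leq s\leq L).
\]
\end{lemma}

\begin{proof}
We may assume that $\lambda\neq0$. We take $a_i=2^i\lambda$ for large integers $i$. Then $a_i^{\otimes s}\in V_0^{\otimes s}$ is a polynomial in $i$ of degree $\leq s$. Hence it suffices to show that the vectors
\[
\bigl(i^l\Li_{-e-s}(2^i\lambda)\bigr)_{0\leq l,s\leq L}
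\]
span $\Q(\lambda)^{(L+1)^2}$ over $\Q$. A linear form which vanishes on them can be expressed through the embeddings $\tau\colon\Q(\lambda)\to\C$. It gives constants $\gamma_{\tau,l,s}\in\C$ such that
\[
\sum_li^l\rho_l(2^i)=0\quad\text{for all large }i,\qquad\text{where }\rho_l(z):=\sum_{\tau,s}\gamma_{\tau,l,s}\Li_{-e-s}(\tau(\lambda)z).
\]
If the rational function $\rho_l$ is nonzero, then $i^l\rho_l(2^i)$ is asymptotic to a nonzero multiple of $i^l2^{e_li}$ for some integer $e_l$. These orders of growth are distinct for distinct $l$, so every $\rho_l$ vanishes. The only pole of $\Li_{-e-s}(\tau(\lambda)z)$ is at $z=1/\tau(\lambda)$, and it has order $e+s+1$. Since the numbers $\tau(\lambda)$ are distinct, all $\gamma_{\tau,l,s}$ vanish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: section}]
For $j\geq2$, let $\cT_j$ be the space of $\xi=\sum c_x[x]\in\Q[R^\flat]$ satisfying
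\begin{align}
\sum c_x[a]\otimes u^{\otimes l}&=0&&(0\leq l\leq j-1),\label{eq: T1}\\
\sum c_x\,a^{\otimes s}\otimes u^{\otimes l}\otimes E_{j-s-l}(x)&=0&&(s\geq1,\ l\geq0,\ s+l\leq j-1).\label{eq: T2}
\end{align}
The first sum is taken in $\Q[k^\flat]\otimes\m^{\otimes l}$, and the second in $V_0^{\otimes s}\otimes\m^{\otimes l}\otimes P/I^{j-s-l}$. Let $B_j'$ be the image of $\cT_j$ in $B_j(R)$. Every $\xi\in\cT_j$ satisfies $\xi|_k=0$, and has the following properties.
\begin{itemize}
\item[(A)] If $j=2$, then $\delta_2\xi=\ol\sigma_2(\xi)\in\Lambda^2\m$. Indeed, the terms $(1-a)\wedge a$ and $(1-a)\wedge u$ sum to zero by \eqref{eq: T1}, and the terms $v\wedge a$ by \eqref{eq: T2}.
\item[(B)] If $j\geq3$, then $\xi_\varphi\in\cT_{j-1}$ for every linear form $\varphi$ on $V$. If $\varphi$ is a linear form on $V_0$, then also $E_{j-1}(\xi_\varphi)=0$. Both statements follow by contracting \eqref{eq: T1} and \eqref{eq: T2}.
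\end{itemize}

We first show by induction on $j$ that $B'_j\to\ol B_j(R)$ is injective. Let $\xi\in\cT_j\cap\ol\cR_j(R)$. By Proposition \ref{prop: formal}, we have $\li_j(\xi)=0$ and $\ol\sigma_j(\xi)=0$, so we need only check that $\delta_j\xi=0$. For $j=2$, this follows from (A). For $j\geq3$, we have $E_{j-1}(\xi_\varphi)\in\Sym^{j-1}\m$ for every $\varphi$, by \eqref{eq: contraction} and (B). Hence $\xi_\varphi\in\cT_{j-1}\cap\ol\cR_{j-1}(R)$, which is contained in $\cR_{j-1}(R)$ by the induction hypothesis. Thus all contractions of $\delta_j\xi$ vanish, and so $\delta_j\xi=0$.

We next show that $B'_j\to\ol B_j(R)$ is surjective. Let $j\leq p<jN$, $\lambda\in k$ and $u\in\m$. Take $b_\nu$ as in \eqref{eq: vandermonde} with $D=jN+j$, take $c_i$ and $a_i$ as in Lemma \ref{lem: constants} with $e=p-j$ and $L=j-1$, and let
\[
\xi:=\sum_{i,\nu}c_ib_\nu[a_ie^{\nu u}].
\]
Then $E_j(\xi)=\lambda\br u^p$. Condition \eqref{eq: T1} holds because $l<p$. In \eqref{eq: T2}, the terms of $E_{j-s-l}$ of degree $\geq jN$ vanish by \eqref{eq: inclusions}. Among the others, only the term of degree $p-l$ survives the summation over $\nu$. Its coefficient involves $\sum_ic_i\,a_i^{\otimes s}\otimes\Li_{j-p-s}(a_i)$, which is zero. Hence $\xi\in\cT_j$. Since the elements $\lambda\br u^p$ span $P^{\geq j}/I^j$, surjectivity follows from Proposition \ref{prop: formal}.

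Finally, (A) gives $\delta B'_2\subset\Lambda^2\m$. For $j\geq3$, (B) and the injectivity just proved give $\delta B_j'\subset B'_{j-1}\otimes\m$. Hence the spaces $B'_j\otimes\Lambda^{n-j}\m$ and $\Lambda^n\m$ form the required subcomplex. Since $C(P,n)=\ol C(P,n)$, the last assertion follows from Theorem \ref{thm: reduced}.
\end{proof}

\subsection{The Case of a Graded Algebra}

We now let $k$ be arbitrary, and we suppose that $R=k\otimes R_0$, where $R_0$ is a finite dimensional non-negatively graded commutative $\Q$-algebra with $\Q$ in degree $0$. We call this grading the $t$-degree. Choose a homogeneous presentation $P_0=\Q[t_1,\ldots,t_e]$ of $R_0$, with $t_i$ of $t$-degree $w_i>0$. Then $k\otimes P_0$ is a presentation of $R$. Filtering $C(k\otimes P_0,n)$ by the degree in $\Omega_k^\bullet$, we obtain a finite filtration whose graded pieces are
\begin{equation}\label{eq: graded}
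C(P_0,n-q)\otimes\Omega_k^q\qquad(0\leq q<n),
\end{equation}
shifted by $q$, with the differential acting on the first factor.

Let $\eta$ be a cocycle in $C(P_0,n-q)$ which is homogeneous of $t$-degree $w$. Note that $w>0$. The class of $\eta$ is that of $r(\gamma)$ for some cocycle $\gamma\in\Gamma^\circ(R_0,n-q)$. This follows from Proposition \ref{prop: section} if $n-q\geq2$, and from $r(e^u)=-\br u$ if $n-q=1$. For $\lambda\in k^\times$, let $f_\lambda\colon R_0\to R$ be the morphism given by $t_i\mapsto\lambda^{w_i}t_i$. We use the same notation for its lift $P_0\to k\otimes P_0$. For $b_1,\ldots,b_q\in k^\times$, the element
\[
f_\lambda(\gamma)\wedge b_1\wedge\cdots\wedge b_q
\]
is a cocycle in $\Gamma^\circ(R,n)$. Since $h$ commutes with right multiplication by $\Omega_k^\bullet$, its regulator is $r(f_\lambda(\gamma))\wedge d\log b_1\wedge\cdots\wedge d\log b_q$. By functoriality, the class of this form is represented in $C(k\otimes P_0,n)$ by the cocycle
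\begin{equation}\label{eq: cocycles}
f_\lambda(\eta)\wedge d\log b_1\wedge\cdots\wedge d\log b_q.
\end{equation}
This cocycle lies in the $q$-th step of the filtration, and its image in \eqref{eq: graded} is
\[
\eta\otimes\lambda^w\,d\log b_1\wedge\cdots\wedge d\log b_q.
\]
The $w$-th powers span $k$ over $\Q$, as one sees by taking finite differences. Hence the classes of these images span the cohomology of \eqref{eq: graded}. Any cocycle in the $q$-th step of the filtration can therefore be moved into the next step by subtracting a coboundary and a combination of the cocycles \eqref{eq: cocycles}. Since the filtration is finite, the cocycles \eqref{eq: cocycles} span $H^\bullet_\dR(R,n)$.

For any $R$, a class in $H^1(\Gamma^\circ(R,n))$ is represented by some $\xi\in\cA_n(R)$ with $\xi|_k\in\cR_n(k)$, and by Definition \ref{def: Bloch} it vanishes if $\li_n(\xi)=0$. Together with Proposition \ref{prop: section} and Theorem \ref{thm: K}, this completes the proof of the following theorem.

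\begin{theorem}\label{main theorem}
Let $n\geq2$, and let $R$ be an Artinian $k$-algebra. Assume that $k$ is algebraic over $\Q$, or that $R=k\otimes R_0$ for a graded $\Q$-algebra $R_0$ as above. Then
\[
r\colon H^i(\Gamma^\circ(R,n))\to H^{i-1}_\dR(R,n)
\]
is surjective for all $i$. For $i=1$ it is an isomorphism, given by $\li_n$. If $R$ is a complete intersection, then the target is $K^{(n)}_{2n-i}(R,\m)$.
\end{theorem}

We conclude by specializing to $R=k_m$.

\begin{corollary}\label{cor: main}
Let $m,n\geq2$. The functions $\li_{n,w}$ of \eqref{eq: explicit}, for $(n-1)m<w<nm$, vanish on the reduction modulo $t^m$ of every $\xi\in\Q[k[[t]]^\flat]$ with $\sigma_n(\xi)=0$. They induce an isomorphism
\[
H^1(\Gamma^\circ(k_m,n))\xrightarrow{\ \cong\ }k^{m-1}\cong K^{(n)}_{2n-1}(k_m,(t)).
\]
\end{corollary}

\begin{proof}
Sending $\br u$ to the representative of $u$ of degree $<m$ defines a map of presentations $P\to k[t]$. It takes $\li_n(x)$ to the series \eqref{eq: explicit} modulo $t^{nm}$. The first assertion now follows from Proposition \ref{prop: functional}. The second follows from Theorem \ref{main theorem} and Example \ref{ex: truncated}.
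\end{proof}

\begin{example}
Let $m=2$ and $b\in k$. Then
\[
\li_{n,2n-1}(a(1+bt))=\Li_{1-n}(a)\frac{b^{2n-1}}{(2n-1)!},
\]
which is, up to normalization, the additive polylogarithm of \cite{Unv10}. Consider
\[
\xi:=\sum_{\nu=0}^{2n-1}(-1)^{\nu+1}\binom{2n-1}{\nu}[a(1+\nu bt)].
\]
The coefficients annihilate all polynomials in $\nu$ of degree $<2n-1$. The value $\li_j(a(1+\nu bt))$ is a polynomial in $\nu$ of degree $<2j$, the value of $\delta_2$ has degree $\leq2$, and each contraction raises the degree by at most one. By induction on $j$, all $(n-j)$-fold contractions of $\xi$ lie in $\cR_j(k_2)$ for $2\leq j<n$, and $\xi\in\cA_n(k_2)$. Thus $\xi$ represents the class $\Li_{1-n}(a)b^{2n-1}$ in $K^{(n)}_{2n-1}(k_2,(t))\cong k$.
\end{example}

\end{document}
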